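\documentclass{amsart}

\usepackage{amsmath, amssymb, mathrsfs}

\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Aubert duals of depth-zero discrete series]{Aubert duals of depth-zero discrete series are automorphic in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the Aubert dual of a depth-zero discrete series representation of a tamely ramified reductive group over $\mathbb{F}_q((t))$ is a local component of a square-integrable automorphic representation, as Arthur's conjectures predict. More precisely, we determine the discrete spectrum over $\mathbb{F}_q(t)$ which is of depth zero at $0$ and $\infty$ and unramified elsewhere: it has multiplicity one, and is in bijection with the depth-zero discrete series. The proof computes no residues of Eisenstein series. It rests on a globalization by Poincar\'e series which applies to all representations of depth zero, cuspidal or not.
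\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over a non-Archimedean local field $F$. The Aubert involution $\pi \mapsto \widehat{\pi}$ on irreducible representations of $G(F)$ exchanges the Steinberg representation with the trivial one \cite{au}. If $\rho$ belongs to the discrete series, then $\widehat{\rho}$ should lie in the Arthur packet obtained by reading the ${\rm SL}_2$ in the Langlands parameter of $\rho$ as an Arthur ${\rm SL}_2$. The conjectures of \cite{ar89} thus lead one to expect that $\widehat{\rho}$ is a local component of a square-integrable automorphic representation. Unless $\rho$ is cuspidal, $\widehat{\rho}$ is not tempered, and neither Poincar\'e series of matrix coefficients nor limit multiplicity formulas detect it.

For ${\rm GL}_n$ the expectation follows from the description of the residual spectrum \cite{mw89}, and for classical groups over number fields one has the endoscopic classification \cite{ar13}. For groups of arbitrary type, the results known to us concern representations with Iwahori-fixed vectors. The spherical case is treated through residues of Borel Eisenstein series by M{\oe}glin, Miller, Kazhdan--Okounkov, De Martino--Heiermann--Opdam and Hegde \cite{mo,mi,ko,dho,he}; see also \cite{glr} for everywhere unramified forms over function fields. The closest work to ours is that of A.~Prasad \cite{p02,p03}. For split groups over $\mathbb{F}_q(t)$, he describes the discrete spectrum with Iwahori level at two places in terms of the affine Hecke algebra. At the other extreme, H.~Yu counts cusp forms over $\mathbb{F}_q(t)$ with two components of Deligne--Lusztig type \cite{yu}.

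Here we establish the expectation for every discrete series representation of depth zero, when $F$ has positive characteristic and $G$ splits over a tamely ramified extension (Theorem~\ref{main}). There is no further condition on the residue field, and $G$ need not be quasi-split. This includes all unipotent discrete series of the split exceptional groups, among them those supported on Levi subgroups of type $B_2$, $D_4$, $E_6$ or $E_7$. Their cuspidal supports are not generic, so the Langlands--Shahidi method does not locate the poles of the relevant Eisenstein series. We construct the square-integrable forms first and obtain poles as a consequence. The problem in positive depth is not settled here.

Poincar\'e series on the projective line, with opposite level structures chosen so that a single term survives, are used by Henniart and Lomel\'i to globalize cuspidal representations \cite{hl}; see \cite{gl} for general groups. We show that in depth zero the operator which forms such series is triangular, and that its diagonal blocks are invertible by a theorem of Howlett and Lehrer \cite{hol} (Theorem~\ref{poincare}). At Iwahori level this goes back to Prasad, and its sheaf-theoretic counterpart is the Radon transform of \cite{yun}. It follows that every irreducible representation of depth zero embeds in a space of automorphic functions. The growth of these functions is governed by the Jacquet modules, and they are square-integrable exactly when Casselman's inequalities hold in reverse.

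\section{A globalization theorem}

\subsection{Notation}\label{notation} Let $k$ be a finite field of characteristic $p$. Put $K = k(t)$, $R = k[t,t^{-1}]$ and $F = K_0 = k((t))$, and let $\A$ be the ring of ad\`eles of $K$. Representations are complex, and those of local groups are smooth.

Let $G$ be a connected reductive group over $F$, and $A_G$ its maximal split central torus. For a parabolic subgroup $P = MN$ we write $\overline{P} = M\overline{N}$ for the opposite one, $\delta_P$ for the modulus character, and $i_P$, $r_P$ for the normalized induction and Jacquet functors. The exponents of $r_P(\pi)$ are the characters by which $A_M(F)$ acts on its irreducible subquotients. Discrete series representations are irreducible and unitary. The Aubert involution preserves cuspidal supports. On Grothendieck groups it commutes with $i_P$ and exchanges $r_P$ with $r_{\overline{P}}$ (Th\'eor\`eme~1.7 and Corollaire~3.9 of \cite{au}). In particular, $r_P(\pi)$ and $r_{\overline{P}}(\widehat{\pi})$ have the same exponents.

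For a point $y$ of the extended building, $G_y$ denotes its stabilizer and $G_y^+$ the pro-$p$ radical of its parahoric subgroup. A representation has depth zero if it is generated by its vectors fixed under the various $G_y^+$. Every representation is canonically the direct sum of one of depth zero and one with no such non-zero vector. This decomposition is compatible with contragredients, parabolic induction and Jacquet functors; see \cite{mp} and \S~II.5 of \cite{vi}.

Suppose that $G$ has been extended to a reductive group scheme over $R$. We set $G_0 = G(K_0)$, $G_\infty = G(K_\infty)$ and $\cK = \prod_{v \neq 0,\infty} G(\mathcal{O}_v)$. We let $\cC$ be the space of functions on $G(K) \backslash G(\A) / \cK$ which are right invariant under some open subgroup of $G_0 \times G_\infty$. A function is called square-integrable if it transforms under $A_G(\A)$ by a unitary character $\omega$ and its absolute value lies in $L^2(G(K)A_G(\A) \backslash G(\A))$. A discrete automorphic representation is an irreducible closed subspace of one of the resulting Hilbert spaces $L^2(G,\omega)$.

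\subsection{Theorem.}\label{main} \emph{Let $G$ be a connected reductive group over $F$ which splits over a tamely ramified extension. Then $G$ extends to a reductive group scheme over $R$ with the following properties:}
\begin{itemize}
   \item[(i)] (Globalization). \emph{For each irreducible depth-zero representation $\pi$ of $G_0$, there is exactly one irreducible depth-zero representation $\pi^\flat$ of $G_\infty$ such that $\pi \otimes \pi^\flat$ embeds in $\cC$. The embedding is unique up to a scalar, and $\pi \mapsto \pi^\flat$ is a bijection.}
   \item[(ii)] (Square-integrability). \emph{The image $\cV(\pi)$ of this embedding consists of square-integrable functions if and only if $\widehat{\pi}$ belongs to the discrete series.}
   \item[(iii)] (Discrete spectrum). \emph{For each depth-zero discrete series representation $\rho$ of $G_0$, the space $\cV(\widehat{\rho})$ generates a discrete automorphic representation $\Pi(\rho)$ with
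   \begin{equation*}
      \Pi(\rho)_0 \simeq \widehat{\rho}.
   \end{equation*}
   These are all the discrete automorphic representations which have non-zero $\cK$-fixed vectors and depth zero at $0$ and $\infty$. Each occurs with multiplicity one.}
   \item[(iv)] (Cuspidality). \emph{$\Pi(\rho)$ is cuspidal if and only if $\rho$ is cuspidal.}
\end{itemize}

The proof occupies \S~3. If $G$ is split, the group scheme is the constant one. In general it comes with a split subtorus $S$ which is maximal split over $F$. The parabolic subgroups $P = MN$ with $S \subset M$, which we call semi-standard, are defined over $R$, and the theorem holds for the group schemes $M$ as well. We first comment on the statement and give two applications.

\subsection{Remark} The tame Weil group of $\mathbb{P}^1_k - \{0,\infty\}$ coincides with that of $K_0$, and with that of $K_\infty$. A tame elliptic Arthur parameter on this curve is therefore the same thing as a tame discrete Langlands parameter over $F$, and its global centralizer equals its centralizers at $0$ and $\infty$. Arthur's multiplicity formula then predicts that each member of the packet at $0$ is paired with exactly one member of the packet at $\infty$. Property~(iii) is this prediction, in a form which does not mention packets. No case of the Langlands correspondence is used below.

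\subsection{Remark} Depth zero is essential to our argument. It identifies the linear forms on $\pi$ invariant under a certain arithmetic group with the dual of $\pi^{G_x^+}$, and the latter space vanishes in positive depth. We prove nothing for such representations, for wildly ramified groups, or over number fields.

\subsection{}\label{tempered} The first application concerns tempered representations. For split adjoint groups and representations with Iwahori-fixed vectors, the unitarity assertion is known from the work of Barbasch and Moy \cite{bm}.

\medskip

\noindent{\bf Corollary.} \emph{Let $\rho$ be an irreducible tempered representation of $G_0$ of depth zero. Then $\widehat{\rho}$ is unitarizable and weakly contained in $L^2(G(K) \backslash G(\A))$.}

\medskip

\noindent\emph{Proof.} We have $\rho \subset i_P(\rho_M)$, with $P$ semi-standard and $\rho_M$ a depth-zero discrete series representation of $M(F)$. Thus $\widehat{\rho}$ is a constituent of $i_P(\widehat{\rho}_M)$, which is the component at $0$ of the unitary representation $i_P(\Pi(\rho_M))$. The latter is weakly contained in $L^2(G(K) \backslash G(\A))$, by the spectral decomposition \cite{mw95}. \qed

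\subsection{Poles of Eisenstein series} The second application says that every positive point of reducibility in depth zero comes from a global pole. Let $P = MN$ be a maximal proper semi-standard parabolic subgroup. Let $\sigma$ be an irreducible unitary cuspidal representation of $M(F)$ of depth zero, and let $\tau = \Pi(\sigma)$ be the corresponding cuspidal representation of $M(\A)$.

\medskip

\noindent{\bf Corollary.} \emph{If $s_0 > 0$ and $i_P(\sigma \otimes \delta_P^{s_0})$ is reducible, then the Eisenstein series on $i_P(\tau \otimes \delta_P^s)$ has a pole at $s = s_0$.}

\medskip

\noindent\emph{Proof.} The reducible representation has a discrete series subrepresentation $\rho$ (\S~7 of \cite{ca}), and $\Pi(\rho)$ is not cuspidal. The Levi subgroup $M_1$ in its cuspidal support is proper and contains an $F$-conjugate of $M$, so it is maximal. By the spectral decomposition \cite{mw95}, $\Pi(\rho)$ is then spanned by residues of Eisenstein series from a parabolic $K$-subgroup $P_1 = M_1N_1$, taken at a cuspidal representation $\tau_1$ whose real exponent is positive for $P_1$.

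At the place $0$, the pair $(M_1,\tau_{1,0})$ is conjugate to $(M,\sigma \otimes \delta_P^{s_0})$. By positivity the conjugation takes $P_1$ to $P$. Parabolic $K$-subgroups which are conjugate over $F$ are conjugate over $K$, so we may assume $(P_1,M_1) = (P,M)$, and then $\tau_{1,0} \simeq \sigma \otimes \delta_P^{s_0}$. Moreover, $\tau_1$ has depth zero at $\infty$ and has $M(\mathcal{O}_v)$-fixed vectors for $v \neq 0, \infty$. Property~(i) for $M$ gives $\tau_1 = \tau \otimes \delta_P^{s_0}$. \qed

\section{Proof of Theorem~\ref{main}}

\subsection{}\label{model} We begin with the group scheme. Let $S$ be a maximal $F$-split torus of $G$. Choose an $F$-torus containing $S$ which becomes maximal split over the maximal unramified extension. Its centralizer $T$ is a maximal torus, split by a tame extension. We may take this extension to be $F' = k'((u))$, where $u^e = t$, $p \nmid e$, and $k'$ contains the $e$-th roots of unity. Put $R' = k'[u,u^{-1}]$, $K' = k'(u)$ and $\Theta = {\rm Gal}(F'/F)$. Then $R'/R$ is an \'etale Galois extension with group $\Theta$.

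Since $p \nmid e$, the additive form of Hilbert's Theorem~90 gives:
\begin{itemize}
   \item[($*$)] $H^1(\Theta,H)$ is trivial if $H$ is a finite $p$-group or a pro-$p$ group with a separated $\Theta$-stable filtration by open normal subgroups, whose successive quotients are $k'$-vector spaces with semilinear action.
\end{itemize}

Let $(G',T')$ be the split form of $(G,T)$ over $k$, and $\mathcal{N}$ its automorphism group, an extension of a constant group by the adjoint torus $T'_{\rm ad}$. The pair $(G,T)$ is given by a cocycle of $\Theta$ with values in
\begin{equation*}
   \mathcal{N}(F') = \bigl( X_*(T'_{\rm ad}) \otimes (1 + uk'[[u]]) \bigr) \rtimes \mathcal{N}(R').
\end{equation*}
By ($*$), applied to a twist of the first factor, the cocycle is cohomologous to its projection to $\mathcal{N}(R')$. Galois descent now extends $G$, $T$ and $S$ to $R$. From now on $\Theta$ acts through the twisted action, so that $\Lambda = G(R)$ is the group of fixed points in $\Lambda' = G'(R')$. The construction is compatible with passing to semi-standard Levi subgroups.

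\subsection{}\label{buildings} Let $X_0'$ and $X_\infty'$ be the extended buildings of $G'$ at the places $u = 0$ and $u = \infty$ of $K'$. In both, the apartment of $T'$ is a copy of $\cA' = X_*(T') \otimes \mathbb{R}$. We regard $x \in \cA'$ as a point of $X_0'$, and write $\bar{x}$ for the point $-x$ of $X_\infty'$. To an affine root $a = \alpha + m$ we attach the subgroup $U_a \subset \Lambda'$ corresponding to $k'u^m$ in the root group of $\alpha$. Thus $U_a$ lies in $G_x'$, $G_x'^+$, $G_{\bar{x}}'$ or $G_{\bar{x}}'^+$ when $a(x) \geq 0$, $a(x) > 0$, $a(x) \leq 0$ or $a(x) < 0$, respectively. The group $\Theta$ permutes the $U_a$, and acts linearly in the central directions. Hence $x \mapsto \bar{x}$ is $\Theta$-equivariant.

By tame descent (\S~12.9 of \cite{kp}), the buildings $X_0$, $X_\infty$ of $G_0$, $G_\infty$ are the sets of $\Theta$-fixed points in $X_0'$, $X_\infty'$. The groups $G_y$, $G_y^+$ and the connected reductive quotients are likewise obtained from fixed points. The apartment of $S$ in $X_0$ is $\cA = \cA'^{\Theta}$. For $x \in \cA$, the reductive quotients of $G'$ at $x$ and at $\bar{x}$ are the same group, generated by $T'$ and the $U_a$ with $a(x) = 0$, with the same action of $\Theta$. So the reductive quotients of $G$ at $x$ and $\bar{x}$ are isomorphic. The split rank of a group over a local field is that of any of its reductive quotients, hence $S$ is also maximal split over $K_\infty$. The situation is therefore symmetric in $0$ and $\infty$.

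For $x \in \cA$, set
\begin{equation*}
   \Gamma_x = \Lambda \cap G_{\bar{x}}^+, \qquad L_x = \Lambda \cap G_x \cap G_{\bar{x}}, \qquad Y_x = L_x \cA \subset X_0.
\end{equation*}
We view $\Gamma_x$ and $L_x$ as subgroups of $G_0$; the second normalizes the first. The space $X_*(S) \otimes \mathbb{R}$ is the disjoint union of cones $C_P$ indexed by the semi-standard parabolic subgroups $P = MN$: on $C_P$ the roots of $N$ are positive and those of $M$ vanish. The next theorem is the heart of the matter. Its proof is given in \S~4.

\subsection{Theorem.}\label{poincare} \emph{Let $x \in \cA$. The following assertions hold, as do those obtained by exchanging $0$ and $\infty$.}
\begin{itemize}
   \item[(a)] $G(\A) = G(K) \cdot (G_0 \times G_{\bar{x}}^+ \times \cK)$.
   \item[(b)] \emph{We have $G_x = G_x^+ \rtimes L_x$ and $\Gamma_x \cap G_x = 1$. The set $Y_x$ meets each $\Gamma_x$-orbit in $X_0$ exactly once.}
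   \item[(c)] \emph{For semi-standard $P = MN$, we have $N(F) = (\Gamma_x \cap N(F))(G_x \cap N(F))$. If $y \in x + C_P$, then $\Gamma_x \cap G_y \subset N(F)$.}
   \item[(d)] \emph{For every $y \in \cA$, the $G_0$-equivariant map}
   \begin{equation*}
      {\rm P}_x : C_c^\infty(G_x^+ \backslash G_0) \longrightarrow C_c^\infty(\Gamma_x \backslash G_0), \qquad {\rm P}_x f(g) = \sum_{\gamma \in \Gamma_x} f(\gamma g),
   \end{equation*}
   \emph{is bijective on $G_y^+$-fixed vectors.}
\end{itemize}

\subsection{}\label{proofi} We prove property~(i). By (a), we have
\begin{equation}\label{quotient}
   G(K) \backslash G(\A) / \cK = \Lambda \backslash (G_0 \times G_\infty), \qquad \Lambda \backslash (G_0 \times G_\infty) / G_{\bar{x}}^+ = \Gamma_x \backslash G_0.
\end{equation}
Choose a finite set $\Sigma \subset \cA$ which meets every orbit of facets in $X_0$, and such that $\overline{\Sigma}$ does the same in $X_\infty$. Let $e_x$ be the idempotent of $G_x^+$, and form the matrix algebra
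\begin{equation*}
   \cH_0 = \bigoplus_{x,y \in \Sigma} e_y * C_c^\infty(G_0) * e_x.
\end{equation*}
The functor $V \mapsto \bigoplus_{y \in \Sigma} V^{G_y^+}$ is an equivalence from depth-zero representations to $\cH_0$-modules. Define $\cH_\infty$ in the same way from $\overline{\Sigma}$.

Let $\cC_c \subset \cC$ be the subspace of functions with compact support, so that $\cC$ is the contragredient of $\cC_c$. The algebras $\cH_0$ and $\cH_\infty$ have commuting actions on
\begin{equation*}
   B = \bigoplus_{x,y \in \Sigma} \cC_c^{\,G_y^+ \times G_{\bar{x}}^+}.
\end{equation*}
Let $b \in B$ have as its $(x,x)$-component the characteristic function of $\Lambda(G_x^+ \times G_{\bar{x}}^+)$, its other components being zero. Under \eqref{quotient}, that function is the image by ${\rm P}_x$ of the characteristic function of $G_x^+$. So (d) says that $B$ is a free $\cH_0$-module with basis $b$. By symmetry, it is also a free $\cH_\infty$-module with basis $b$.

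Now let $\pi$ be irreducible of depth zero, and let $E$ be the simple $\cH_0$-module attached to its contragredient. The space $W = \Hom_{G_0}(\pi,\cC)$ is a smooth representation of $G_\infty$, and by duality
\begin{equation*}
   \bigoplus_{x \in \Sigma} W^{G_{\bar{x}}^+} = \Hom_{\cH_0}(B,E) \simeq E,
\end{equation*}
the last map being $\phi \mapsto \phi(b)$. Here $\cH_\infty$ acts by precomposition, through the anti-involution induced by $g \mapsto g^{-1}$. If $\phi \neq 0$, then $\phi(\cH_\infty b) = \phi(B) = E$. Hence the left hand side is a simple $\cH_\infty$-module, and the depth-zero part of $W$ is an irreducible representation $\pi^\flat$. This gives existence, uniqueness and multiplicity one. The same argument with the places exchanged shows that $\pi \mapsto \pi^\flat$ is bijective.

\subsection{}\label{constant} Let $V$ be the space of $\pi$, and write $V_y = V^{G_y^+}$. Fix $x \in \cA$. For $H = \Gamma_x$ or $G_x^+$, Frobenius reciprocity identifies the $H$-invariant linear forms on $V$ with the $G_0$-maps from $C_c^\infty(H \backslash G_0)$ to the contragredient of $\pi$. Up to a constant, composing with ${\rm P}_x$ amounts to restricting a linear form to $V_x$. By (d), ${\rm P}_x$ is an isomorphism on depth-zero parts. Thus every linear form on $V_x$ has a unique $\Gamma_x$-invariant extension to $V$. In other words, there is a unique $\Gamma_x$-invariant linear map
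\begin{equation*}
   \ell_x : V \longrightarrow V_x
\end{equation*}
which is the identity on $V_x$. By uniqueness it commutes with $L_x$. By \S~\ref{proofi}, the $G_{\bar{x}}^+$-fixed vectors of $\cV(\pi)$, seen on $\Gamma_x \backslash G_0$, are spanned by the coordinates of the functions $g \mapsto \ell_x(\pi(g)v)$, $v \in V$.

Let $P = MN$ be semi-standard, and $j : V \rightarrow V_N$ the projection onto the unnormalized Jacquet module. Put $N_y = N(F) \cap G_y$, and let $V_{N,x}$ be the subspace of $V_N$ fixed by $M(F) \cap G_x^+$.

\medskip

\noindent{\bf Lemma.} \emph{There is an injective linear map $\ell_N : V_{N,x} \rightarrow V_x$ such that, for all $y \in x + C_P$,
\begin{equation*}
   j(V_y) = V_{N,x}, \qquad \ell_x|_{V_y} = \ell_N \circ j, \qquad |\Gamma_x \cap G_y| = [N_y : N_x].
\end{equation*}
}
\emph{Proof.} By (b) and (c), $N_x$ is a fundamental domain for $\Gamma_x \cap N(F)$ in $N(F)$. With measures of mass one, the formula
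\begin{equation}\label{ct}
   \ell_N(j(v)) = \int_{(\Gamma_x \cap N(F)) \backslash N(F)} \ell_x(\pi(n)v) \, dn = \int_{N_x} \ell_x(\pi(n)v) \, dn
\end{equation}
defines a linear map on $V_N$. Let $y \in x + C_P$. Then $N_x \subset G_y^+$, so $\ell_N \circ j = \ell_x$ on $V_y$. The group $G_y^+$ has an Iwahori factorization with respect to $P$, and $M(F) \cap G_y^+ = M(F) \cap G_x^+$. Jacquet's lemma (Theorem~3.3.3 of \cite{ca}) gives $j(V_y) = V_{N,x}$. When $y$ is close to $x$ we have $G_x^+ \subset G_y^+$, so $\ell_x$ is the identity on $V_y$. It follows that $\ell_N$ is injective on $V_{N,x}$. Finally, (c) gives $N_y = (\Gamma_x \cap G_y)N_x$, whence the last formula. \qed

\subsection{}\label{proofii} We prove property~(ii). Let $\Omega \subset S(F)$ be the lattice of elements $\lambda(t)$, $\lambda \in X_*(S)$. It acts freely and cocompactly on $\cA$ by translations. For semi-standard $P = MN$, put
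\begin{equation*}
   \Omega_M = \Omega \cap A_M(F), \qquad \Omega_P^+ = \{ z \in \Omega_M : |\alpha(z)| \geq 1 \text{ for all roots } \alpha \text{ of } N \}.
\end{equation*}
The functions in $\cV(\pi)$ transform by a character of $A_G(\A)$. Since $A_G(K)\Omega_G$ is cocompact in $A_G(\A)$, this character is unitary exactly when the central character of $\pi$ is. Both conditions in (ii) require this, and we assume it.

The space $\cV(\pi)$ is generated by its vectors fixed under the groups $G_y^+ \times G_{\bar{x}}^+$, $x,y \in \cA$. Give each $V_y$ a $G_y$-invariant norm. By \S~\ref{constant}, $\cV(\pi)$ consists of square-integrable functions if and only if
\begin{equation*}
   \int_{\Omega_G \Gamma_x \backslash G_0} \bigl\| \ell_x \pi(g)|_{V_y} \bigr\|^2 \, dg < \infty \quad \text{for all } x,y \in \cA.
\end{equation*}
The integrand is right $G_y$-invariant. By (b), the integral is a constant multiple of the sum of its values over the points $gy \in Y_x$ modulo $\Omega_G$, with weights $|\Gamma_x \cap G_{gy}|^{-1}$. The terms are invariant under the finite group $L_x$, so only the points of $\cA$ matter for convergence. Further, $\cA \cap G_0 y$ is a finite union of $\Omega$-orbits. Hence our condition is that
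\begin{equation}\label{series}
   \sum_{z \in \Omega / \Omega_G} |\Gamma_x \cap G_{zy}|^{-1} \bigl\| \ell_x \pi(z)|_{V_y} \bigr\|^2 < \infty \quad \text{for all } x,y \in \cA.
\end{equation}

Split this series according to the cone $C_P$ containing $zy - x$, and consider a non-empty part. Replacing $y$ by a translate under $\Omega$, which changes the terms by bounded factors, we may assume $y \in x + C_P$. The elements $z$ in this part then lie in $\Omega_M$. For such $z$ and $v \in V_y$, the lemma gives
\begin{equation*}
   \ell_x(\pi(z)v) = \delta_P(z)^{1/2} \, \ell_N \bigl( r_P(\pi)(z) j(v) \bigr), \qquad |\Gamma_x \cap G_{zy}| = \delta_P(z) \, |\Gamma_x \cap G_y|.
\end{equation*}
Since $j : V_y \rightarrow V_{N,x}$ is onto and $\ell_N$ is injective, the term indexed by $z$ lies between two fixed positive multiples of
\begin{equation}\label{term}
   \bigl\| r_P(\pi)(z)|_{V_{N,x}} \bigr\|^2.
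\end{equation}
We claim that \eqref{series} is equivalent to the following condition:
\begin{equation}\label{exponents}
   |\chi(z)| < 1 \quad \text{for all } P, \text{ all exponents } \chi \text{ of } r_P(\pi), \text{ and all } z \in \Omega_P^+ - \Omega_G.
\end{equation}

Assume \eqref{exponents}. Modulo central directions, each linear form $\log |\chi|$ is negative on the non-zero vectors of the closed rational cone spanned by $\Omega_P^+$. The elements $z$ under consideration stay within a bounded distance of that cone. The norm in \eqref{term} is at most $\max_\chi |\chi(z)|$ times a polynomial in $z$. It therefore decays exponentially, and \eqref{series} holds.

Conversely, suppose that $|\chi(z)| \geq 1$ for some $P$, $\chi$ and $z$ as in \eqref{exponents}. By transitivity of Jacquet functors, we may enlarge $P$ so that $z$ translates $\cA$ by a vector of $C_P$. The generalized $\chi$-eigenspace of $r_P(\pi)$ has depth zero, so it meets $V_{N,x}$ non-trivially for some $x \in \cA$. Take $y = x$. By \eqref{term}, the terms of \eqref{series} indexed by $z^n$, $n \geq 1$, are bounded below by a positive constant. The series diverges, and the claim follows.

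Casselman's criterion (Theorem~4.4.6 of \cite{ca}) says that an irreducible representation $\rho$ with unitary central character is in the discrete series if and only if, for all $P$, the exponents of $r_{\overline{P}}(\rho)$ have absolute value less than $1$ on $\Omega_P^+ - \Omega_G$. By \S~\ref{notation}, for $\rho = \widehat{\pi}$ this is \eqref{exponents}. Property~(ii) is proved.

\subsection{} Let $\rho$ be a depth-zero discrete series representation, and $\pi = \widehat{\rho}$. Then $\pi$ has depth zero, and $\cV(\pi)$ lies in some $L^2(G,\omega)$. Let $\Pi(\rho)$ be the closed $G(\A)$-stable subspace it generates. The spherical Hecke operators outside $\{0,\infty\}$ commute with $G_0 \times G_\infty$, so by (i) they act on $\cV(\pi)$ by scalars. Hence $\Pi(\rho)^{\cK}$ is the closure of $\cV(\pi)$. This space is irreducible under $G_0 \times G_\infty$ and generates $\Pi(\rho)$, so $\Pi(\rho)$ is irreducible.

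Conversely, let $\Pi$ be a discrete automorphic representation as in (iii). Its smooth $\cK$-fixed vectors contain a copy of $\Pi_0 \otimes \Pi_\infty$, which equals $\cV(\Pi_0)$ by (i). By (ii), $\widehat{\Pi}_0$ is in the discrete series, and $\Pi = \Pi(\widehat{\Pi}_0)$ as spaces of functions. This proves (iii).

If $\rho$ is cuspidal, then $\pi = \rho$, and all proper constant terms of $\Pi(\rho)$ vanish because they factor through Jacquet modules at $0$. Otherwise $V_{N,x} \neq 0$ for some proper semi-standard $P$ and some $x \in \cA$. By strong approximation for $N$, the coordinates of \eqref{ct} are values of constant terms along $P$ of elements of $\cV(\pi)$. By the lemma they are not all zero. This proves (iv). \qed

\section{Proof of Theorem~\ref{poincare}}

We work first with the split group $G'$ and then descend. For $x \in \cA'$, define $\Gamma_x'$, $L_x'$ and $Y_x' = L_x'\cA'$ as in \S~\ref{buildings}, with $G'$ in place of $G$. We equip $X_0'$ with a $\Theta$-invariant building metric $d$. By symmetry it is enough to prove the assertions as they are stated.

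\subsection{}\label{split} Let $C$ be an alcove of $\cA'$, and let $I_C$ be the subgroup of $\Lambda'$ fixing $\overline{C} \subset X_\infty'$ pointwise. We use three standard facts.
\begin{itemize}
   \item[(1)] Every $I_C$-orbit in $X_0'$ meets $\cA'$ in exactly one point.
   \item[(2)] For $y \in \cA'$, the group $I_C \cap G_y'$ is the product of $T'(k')$ and of the finitely many $U_a$ with $a|_C < 0 \leq a(y)$.
   \item[(3)] For $x,y \in \cA'$, the group $G_x' \cap G_y'$ is topologically generated by its elements normalizing $T'$ and by the $U_a$ with $a(x) \geq 0$, $a(y) \geq 0$. Its subgroup $G_x'^+ \cap G_y'$ is topologically generated by the pro-$p$ part $T'^+$ of $T'(F')$ and by the $U_a$ with $a(x) > 0$, $a(y) \geq 0$. Two ordered pairs of points of $\cA'$ which are conjugate under $G'(F')$ are conjugate under the normalizer of $T'$.
\end{itemize}
The first two express the Birkhoff decomposition for the twin building of $\Lambda'$; see Chapters~6 and~8 of \cite{ab} and Proposition~1.1 of \cite{hny}. For the third, see \S\S~6.4 and~7.4 of \cite{bt}.

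The normalizer of $T'$ in $G'(F')$ is the product of $T'^+$ and of its normalizer in $\Lambda'$, and the latter commutes with $x \mapsto \bar{x}$. So $L_x'$ contains the stabilizer of $x$ in that normalizer, as well as the $U_a$ with $a(x) = 0$. By (3), it maps onto $G_x'/G_x'^+$, and likewise onto $G_{\bar{x}}'/G_{\bar{x}}'^+$.

From now on we take $x$ in the closure of $C$, so that $\Gamma_x' \subset I_C$. In (2), the factors with $a(x) < 0$ lie in $\Gamma_x'$. The remaining ones generate with $T'(k')$ a subgroup of $L_x'$ which injects into $G_{\bar{x}}'/G_{\bar{x}}'^+$. Therefore, for $y \in \cA'$,
\begin{equation}\label{stabilizer}
   \Gamma_x' \cap G_y' = \prod_{a(x) < 0 \leq a(y)} U_a, \qquad I_C \cap G_y' \subset (\Gamma_x' \cap G_y')(L_x' \cap G_y').
\end{equation}
In particular $\Gamma_x' \cap G_x' = 1$. Together with the symmetric statement, this gives
\begin{equation}\label{levi}
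   G_x' = G_x'^+ \rtimes L_x', \qquad G_{\bar{x}}' = G_{\bar{x}}'^+ \rtimes L_x', \qquad I_C \subset \Gamma_x' \rtimes L_x'.
\end{equation}

\subsection{Lemma.}\label{distance} \emph{The set $Y_x'$ meets each $\Gamma_x'$-orbit and each $G_x'^+$-orbit in $X_0'$ exactly once. For $y \in Y_x'$ and $\gamma \in \Gamma_x'$, we have
\begin{equation*}
   d(x,\gamma y) \geq d(x,y),
\end{equation*}
with equality only if $\gamma y = y$.}

\medskip

\noindent\emph{Proof.} We start with the inequality. Conjugating by $L_x'$, we may assume $y \in \cA'$. By (1), there is a retraction ${\rm pr} : X_0' \rightarrow \cA'$ constant on $I_C$-orbits. On each closed alcove it agrees with an element of $I_C$, so it preserves the length of piecewise linear paths. As it fixes $x$ and sends $\gamma y$ to $y$, the inequality follows.

Suppose that equality holds. Let $y_s$ and $z_s$, $0 \leq s \leq 1$, be the geodesics from $x$ to $y$ and to $\gamma y$. Then ${\rm pr}(z_s) = y_s$. So there are a subdivision $0 = s_0 < \cdots < s_m = 1$ and elements $h_i \in I_C$ with $z_s = h_i y_s$ on $[s_{i-1},s_i]$. For $0 < i < m$, the element $h_i^{-1}h_{i+1}$ fixes $y_{s_i}$. By (2), it is a product of elements of $T'(k')$ and of groups $U_a$ with $a(x) \leq 0 \leq a(y_{s_i})$. Such an affine root has $a(y) \geq 0$, hence $h_i^{-1}h_{i+1}$ fixes $y$. Thus $\gamma y = h_1 y$. Since $h_1$ fixes $x$, it lies in $L_x'$. Now $\gamma^{-1}h_1 \in I_C \cap G_y'$, and \eqref{stabilizer} and \eqref{levi} force $\gamma \in G_y'$.

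By (1) and \eqref{levi}, $X_0' = \Gamma_x' Y_x'$. By what precedes, a point of $Y_x'$ is the unique point of its $\Gamma_x'$-orbit closest to $x$. This settles the $\Gamma_x'$-orbits.

Next, $X_0' = G_x'\cA' = G_x'^+ Y_x'$. Suppose that $l_2y_2 = gl_1y_1$, with $g \in G_x'^+$, $l_i \in L_x'$ and $y_i \in \cA'$. By (3), $y_1$ and $y_2$ are conjugate under $L_x'$, so we may assume that both equal $y$. Again by (3), $G_x' \cap G_y' = (G_x'^+ \cap G_y')(L_x' \cap G_y')$. Applied to $l_2^{-1}gl_1$, this shows that $l_2^{-1}l_1$ fixes $y$. \qed

\subsection{}\label{descent} Let $x \in \cA$. We prove (b) and (c). The first two assertions of (b) follow from \S~\ref{split} by taking $\Theta$-fixed points. Since $X_0 = G_x\cA = G_x^+Y_x$, Lemma~\ref{distance} shows that $Y_x$ meets each $G_x^+$-orbit in $X_0$ exactly once, and that $Y_x = Y_x' \cap X_0$.

We make two observations. First, a $\Theta$-stable $\Gamma_x'$-orbit in $X_0'$ meets $Y_x$, because its point closest to $x$ is fixed by $\Theta$. Second,
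\begin{equation}\label{h1}
   H^1(\Theta,\Gamma_x' \cap G_y') = 1 \quad \text{for } y \in Y_x.
\end{equation}
Indeed, we may assume $y \in \cA$. We then filter the product in \eqref{stabilizer} by the positive numbers $a(y) - a(x)$, and apply ($*$).

Given $z \in X_0$, let $y \in Y_x$ lie in $\Gamma_x'z$. The elements of $\Gamma_x'$ taking $y$ to $z$ form a $\Theta$-stable coset of $\Gamma_x' \cap G_y'$. By \eqref{h1} one of them lies in $\Gamma_x$. This completes the proof of (b).

Let $P = MN$ be semi-standard. Each root group in $N(F')$ is the direct sum of its intersections with $\Gamma_x'$ and $G_x'$: one cuts a Laurent series in two. By induction along the filtration of $N$ defined by a vector of $C_P$, we get $N(F') = (\Gamma_x' \cap N(F'))(G_x' \cap N(F'))$. The factorization is unique, so it passes to $\Theta$-fixed points. If $y \in x + C_P$, every affine root in \eqref{stabilizer} increases from $x$ to $y$, so its gradient is a root of $N$. This proves (c).

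\subsection{} We prove (a). Let $\A'$ and $\cK'$ be the analogues over $K'$ of $\A$ and $\cK$. Since $R'$ is a principal ideal domain, the Iwasawa decomposition gives
\begin{equation*}
   G'(\A') = G'(K') \cdot \bigl( G'(K_0') \times G'(K_\infty') \times \cK' \bigr).
\end{equation*}
By (1) and (3) at $\infty$, the groups $\Lambda'$ and $G'(K_\infty')$ have the same orbit through $\bar{x}$. With \eqref{levi}, this yields $G'(K_\infty') = \Lambda' G_{\bar{x}}'^+$.

Let $g \in G(\A)$. By the above, the set
\begin{equation*}
   D = \bigl\{ \gamma \in G'(K') : \gamma^{-1}g \in G'(K_0') \times G_{\bar{x}}'^+ \times \cK' \bigr\}
\end{equation*}
is not empty. It is a $\Theta$-stable coset of $\Gamma_x'$. The points $\gamma^{-1}x$, $\gamma \in D$, form a $\Theta$-stable $\Gamma_x'$-orbit, which contains some $y \in Y_x$. Those $\gamma \in D$ with $\gamma^{-1}x = y$ form a $\Theta$-stable coset of $\Gamma_x' \cap G_y'$. By \eqref{h1}, one of them belongs to $G(K)$, and (a) follows.

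\subsection{}\label{opposite} Let $z \in x + C_P$, with $P = MN$. The images $\mathsf{U}$ and $\overline{\mathsf{U}}$ of $N(F) \cap G_z$ and $\overline{N}(F) \cap G_z$ in $G_z/G_z^+$ are the groups of rational points of the unipotent radicals of two opposite parabolic subgroups of the reductive quotient at $z$. Under $G_z/G_z^+ \simeq L_z$ they correspond to $L_z \cap N(F)$ and $L_z \cap \overline{N}(F)$.

An affine root vanishing at $z$ is negative at $x$ if its gradient is a root of $N$, positive at $x$ if it is a root of $\overline{N}$, and zero at $x$ otherwise. Using \eqref{stabilizer} and (3), and taking $\Theta$-fixed points in $G_z' = G_z'^+ \rtimes L_z'$, we obtain
\begin{align*}
   L_z \cap N(F) &\subset \Gamma_x \cap G_z \subset (L_z \cap N(F)) \, G_z^+, \\
   L_z \cap \overline{N}(F) &\subset G_x^+ \cap G_z \subset (L_z \cap \overline{N}(F)) \, G_z^+.
\end{align*}
So $\Gamma_x \cap G_z$ has image $\mathsf{U}$, while $G_x^+ \cap G_z$ has image $\overline{\mathsf{U}}$.

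The theorem of Howlett and Lehrer \cite{hol} concerns the unipotent radicals $\mathsf{U}_1$, $\mathsf{U}_2$ of two parabolic subgroups of a finite reductive group which share a Levi subgroup. It asserts that in any complex representation, averaging over $\mathsf{U}_2$ maps the $\mathsf{U}_1$-fixed vectors bijectively onto the $\mathsf{U}_2$-fixed vectors. Consequently, for every representation $W$ of $G_z/G_z^+$, the map
\begin{equation}\label{diagonal}
   W^{G_x^+ \cap G_z} \longrightarrow W^{\Gamma_x \cap G_z}, \qquad w \longmapsto \sum_{\gamma \in \Gamma_x \cap G_z} \gamma w,
\end{equation}
is bijective. Conjugating by $L_x$, we see that this holds for all $z \in Y_x$.

\subsection{} It remains to prove (d). Fix $y \in \cA$. For $z \in Y_x \cap G_0y$, let $W_z$ be the space of right $G_y^+$-invariant functions on $\{ g \in G_0 : gy = z \}$. The group $G_z/G_z^+$ acts on it by left translation. Let $H$ be $G_x^+$ or $\Gamma_x$. In both cases $Y_x$ is a set of representatives for $H \backslash X_0$, so restriction of functions gives
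\begin{equation*}
   C_c^\infty(H \backslash G_0)^{G_y^+} = \bigoplus_{z \in Y_x \cap G_0y} W_z^{H \cap G_z}.
\end{equation*}

Take $f$ in the summand indexed by $z$ for $H = G_x^+$. Let $g \in G_0$ be such that $z_1 = gy$ lies in $Y_x$. If $f(\gamma g) \neq 0$ for some $\gamma \in \Gamma_x$, then $\gamma z_1 \in G_x^+z$, and Lemma~\ref{distance} gives
\begin{equation*}
   d(x,z_1) \leq d(x,\gamma z_1) = d(x,z).
\end{equation*}
If equality holds, then $\gamma z_1 = z_1$, and hence $z_1 = z$. Thus ${\rm P}_x$ respects the filtrations of the two spaces by the distance $d(x,z)$. On the graded pieces it is a direct sum of maps \eqref{diagonal}, so it is bijective there. Each ball of $X_0$ contains only finitely many points of $G_0y$. By induction on the distance, ${\rm P}_x$ is bijective on $G_y^+$-fixed vectors. \qed

\end{document}
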